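\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{reminders}[theorem]{Reminders}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)}}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\M}{\mathcal M}
\newcommand{\Otop}{\Omega^{\mathrm{top}}}
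\newcommand{\red}{\mathrm{red}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Hom}{\operatorname{Hom}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\par\smallskip\noindent$\bullet$ \emph{Step #1.}}

\begin{document}

\title[Fukaya categories of Donaldson--Thomas type]{Global Darboux charts and Fukaya categories\\ of Donaldson--Thomas type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an affine d-critical locus, for instance the truncation of a $(-1)$-shifted symplectic derived affine scheme. We prove an Oka principle for the presentations of all of $X$ as the critical locus of one holomorphic function: their existence, and their stable uniqueness near compact sets, are governed by topological data.

We use this to attach a wrapped Fukaya category to $X$, equipped with such data. It is the symplectic counterpart of the glued categories of matrix factorizations. It comes from a Weinstein pair whose relative cohomology is the Donaldson--Thomas cohomology of $X$.

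As an application, the scheme of $\mathrm{SL}_n$-representations of any closed oriented $3$-manifold is a global holomorphic critical locus, and it carries $\Z$-graded Fukaya categories.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main result}
We work over $\C$. By the Darboux theorem of \cite{BBJ}, a $(-1)$-shifted symplectic derived scheme \cite{PTVV} is locally the derived critical locus of a function $f$ on a smooth scheme $U$. Its truncation $X$ remembers these presentations through a d-critical structure \cite{Joy}. The refined invariants of Donaldson--Thomas theory are built by attaching an object to each pair $(U,f)$ and gluing. For vanishing cycles this was done in \cite{BBDJS,KL}. Hennion, Holstein and Robalo developed a general gluing mechanism in \cite{HHR1}, and used it in \cite{HHR2} to glue categories of matrix factorizations up to isotopy.

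A pair $(U,f)$ has a second category, its Fukaya--Seidel category, which mirror symmetry exchanges with matrix factorizations. Our aim is to define this category for $X$. It cannot be obtained by gluing:

\begin{example}
If $X$ is smooth and affine, presented by the pair $(X,0)$, the category in question is the wrapped Fukaya category of $X$. This category vanishes for a disc and does not vanish for $\C^*$. So it is neither a sheaf nor a cosheaf on $X$.
\end{example}

We therefore look for a \emph{global chart}: one complex manifold $U$ and one holomorphic function $f$ with $\Crit(f)=X$, compatibly with the d-critical structure. A chart can always be \emph{stabilized} to $(U\times\C,f+z^2)$. Locally this is the only ambiguity. Globally there are others:

\begin{example}\label{ex:twist}
The functions $y^2$ and $xy^2$ on $\C^*\times\C$ are global charts of $X=\C^*$. Their vanishing cycles have monodromy $+1$ and $-1$ along $X$, so they remain distinct after any number of stabilizations.
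\end{example}

\begin{observation}
The two charts of Example \ref{ex:twist} are already told apart by their Hessians, viewed as continuous families of symmetric forms on a topological vector bundle over $X$.
\end{observation}

We call such a family, when it is locally modelled on the Hessian of a chart, a \emph{Hessian bundle}. Its stable isomorphism class is a \emph{Hessian orientation} (Definition \ref{def:hessian}). This is a topological counterpart of the universal orientation data of \cite{HHR1}. Our main result says that it is the only invariant of a global chart.

\begin{mainthm}[Oka principle, see Section \ref{sec:oka}]\label{A}
Let $X$ be an affine d-critical locus.
\begin{enumerate}
\item Every Hessian orientation of $X$ comes from a global chart.
\item Two global charts with the same Hessian orientation have stabilizations which are isomorphic near any given compact subset of $X$.
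\item If Hessian orientations exist, the group $\widetilde{KO}(X)$ acts transitively on them.
\end{enumerate}
\end{mainthm}

\begin{remark}
Theorem \ref{A} is in the spirit of the theorem of Giroux \cite{Gir} and Latour \cite{Lat} on generating families of real Lagrangian immersions. Part (c) is a global form of the local transitivity theorem of \cite{HHR1}, and its proof adapts an idea from there. The analytic input is Forstneri\v c's Oka principle for stratified fibre bundles \cite{F1}. We do not use the contractibility theorem of \cite{HHR1}.
\end{remark}

\subsection{Application: Fukaya categories of d-critical loci}
By Theorem \ref{A}, an invariant of germs of charts along a compact set which is unchanged by stabilization depends only on $X$ and its Hessian orientation. The invariant need not be local.

We apply this to the \emph{Milnor pair} $(N,F)$ of a global chart. Here $N$ is a thin Stein tube around a large compact part of $X$, and $F$ is a nearby fibre of $f$ in the boundary of $N$. Two things have to be proved. The pair must be well defined although $X$ is singular and non-compact and $f$ is transcendental (Section \ref{sec:tubes}). It must also satisfy Kn\"orrer periodicity (Section \ref{sec:knorrer}).

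\begin{mainthm}[see Section \ref{sec:proofB}]\label{B}
Let $X$ be an affine d-critical locus with a Hessian orientation $o$. The partially wrapped Fukaya category of the Milnor pair $(N,F)$ of a global chart $(U,f)$ in the class $o$ depends only on $(X,o)$, up to quasi-equivalence. We denote it by $\W(X,o)$. It is a finitely generated $\Z/2$-graded $A_\infty$-category over $\Z$, and a topological trivialization of the canonical bundle $K_X$ makes it $\Z$-graded. Moreover:
\begin{enumerate}
\item If $X$ is smooth and $o$ is the class of $(X,0)$, it is the wrapped Fukaya category of $X$. If $X$ is the critical scheme of an isolated singularity, it is the category of the Milnor tube stopped at the Milnor fibre.
\item We have $H^{k+\dim U}(N,F;\Z)\simeq H^k(X,\mathcal P)$, where $\mathcal P$ is the perverse sheaf of \cite{BBDJS} for the orientation defined by the chart.
\item For the $\Z/2$-graded category over $\mathbb F_2$, there is a surjection $H^0(X,\mathcal P)\to K_0(\W(X,o))$.
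\end{enumerate}
\end{mainthm}

Invariance under $f\mapsto f+z^2$ is classical for Lefschetz fibrations, see \cite{Sei}. A different periodicity, for potentials of the form $zf$, appears in \cite{AAK,Jef}. In all these works the pair $(U,f)$ is given in advance.

\begin{warning}
We need $X$ to be affine, so Theorem \ref{B} does not apply to projective moduli spaces of sheaves. We construct $\W(X,o)$ only up to quasi-equivalence, and we do not determine how it varies with $o$. It is attached to a neighbourhood of the critical locus, and does not see flow lines between different critical values.
\end{warning}

\subsection{Motivation: complex Chern--Simons theory}
Let $M$ be a closed connected oriented $3$-manifold. Its complex flat connections are the critical points of the Chern--Simons functional. The resulting Donaldson--Thomas theory was proposed in \cite[\S8.2]{KoSo}, and its cohomology is the Floer cohomology of Abouzaid and Manolescu \cite{AM}. Haydys \cite{Hay} proposed a Fukaya--Seidel category for this functional, and Doan and Rezchikov \cite{DR} proposed one for intersections of holomorphic Lagrangians. Both proposals rest on infinite-dimensional analysis.

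In finite dimensions, Ginzburg \cite{Gin} suggested writing the representation scheme as a critical locus by presenting $\C[\pi_1M]$ as a Jacobi algebra. Davison \cite{Dav} showed that no such presentation exists when $M$ is hyperbolic. A holomorphic potential exists nevertheless:

\begin{mainthm}[see Section \ref{sec:three}]\label{Cthm}
The scheme $R=\Hom(\pi_1M,\mathrm{SL}_n)$, with the d-critical structure given by a Heegaard splitting, admits Hessian orientations. In particular, it is the critical locus of a holomorphic function on a finite-dimensional complex manifold. The categories $\W(R,o)$ admit $\Z$-gradings. For $n=2$ and suitable $o$, the groups in Theorem \ref{B}(b) are the framed Floer groups $HP^*_\#(M)$ of \cite{AM}.
\end{mainthm}

\subsection{Outline}
Section \ref{sec:reminders} collects the results that we quote. Section \ref{sec:hessian} introduces Hessian bundles and the action of quadratic bundles on them, and Section \ref{sec:oka} proves the Oka principle. We construct Milnor pairs in Section \ref{sec:tubes}. Section \ref{sec:knorrer} proves Kn\"orrer periodicity and Theorem \ref{B}. Section \ref{sec:applications} treats Lagrangian intersections and $3$-manifolds.

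\subsection{Conventions and notations}
Throughout, $(X,s)$ is an algebraic d-critical locus with $X$ affine of finite type. We assume $X$ connected, and treat a disconnected locus one component at a time. The letter $X$ also denotes the associated complex space and topological space. We write $T_xX$ for the Zariski tangent space.

We identify real tangent vectors with vectors of type $(1,0)$. The Levi form $h_\Psi$ of a strictly plurisubharmonic function $\Psi$ is linear in its first argument. The \emph{gradient} of $\Psi$ is the vector field $Z$ defined by
\[
h_\Psi(v,Z)=\partial\Psi(v)\qquad\text{for all }v.
\]
It is twice the Liouville field of $-d^c\Psi$. For example, the gradient of $|z|^2$ satisfies $Z\cdot z=z$.

\section{Reminders on critical loci, Stein spaces and Liouville pairs}\label{sec:reminders}

\subsection{d-critical loci}
\begin{reminders}[{\cite[\S2]{Joy}}]\label{rem:dcrit}\leavevmode
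\begin{enumerate}
\item Let an open part of $X$ be embedded in a complex manifold $V$, with ideal $I$. Then $s$ defines a section of $\mathcal O_V/I^2$. A holomorphic function $f$ \emph{represents} $s$ if it lifts this section. In that case $df$ vanishes on $X$ and $f$ vanishes on $X_\red$. If $\psi\colon V'\to V$ restricts to the identity of $X$, then $f\circ\psi$ also represents $s$.
\item A \emph{chart} is such a pair $(V,f)$ with $\Crit(f)=X\cap V$ as complex spaces. Finitely many algebraic charts cover $X$. An isomorphism of charts is a biholomorphism of germs which preserves the functions and is the identity on $X$. Near any common point, two charts have isomorphic stabilizations.
\item There is a line bundle $K_X$ on $X_\red$, identified with $K_U^{\otimes2}$ on each chart $(U,f)$. A global chart thus defines a square root of $K_X$. The corresponding perverse sheaf of \cite{BBDJS} is the sheaf of vanishing cycles of $f$.
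\end{enumerate}
\end{reminders}

\begin{lemma}\label{lem:criterion}
Let $f$ represent $s$ on $V$, and let $x\in X$. Then $(V,f)$ is a chart near $x$ if and only if $\ker\Hess_xf=T_xX$. If this holds for the member $f_{t_0}$ of a holomorphic family of representatives $f_t$, then the derivatives of $f_t$ along $V$ generate the pullback of $I$ near $(x,t_0)$.
\end{lemma}

\begin{proof}
The condition is clearly necessary. Conversely, by the splitting lemma we may remove squares and assume $\dim V=\dim T_xX$, so that $I\subset\mathfrak m_x^2$. Removing squares from any chart gives a chart of this dimension, and minimal embeddings of a germ are isomorphic. So there is a chart $(V,f')$ near $x$, and $f-f'\in I^2$. The derivatives of $f$ and $f'$ agree modulo $\mathfrak m_xI$. By Nakayama's lemma, those of $f$ generate $I$. The last assertion is Nakayama's lemma in the parameter.
\end{proof}

\subsection{Stein geometry}
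\begin{reminders}\label{rem:stein}
We use Cartan's Theorems A and B freely. For (a)--(c) see \cite{F2}.
\begin{enumerate}
\item (Siu) A closed Stein subspace of a complex manifold has a basis of Stein neighbourhoods.
\item (Docquier--Grauert) A closed submanifold of a Stein manifold has a neighbourhood isomorphic to a neighbourhood of the zero section of its normal bundle.
\item (Grauert) On a Stein manifold, every topological vector bundle has a holomorphic structure. Every continuous isomorphism of holomorphic bundles is homotopic to a holomorphic one.
\item (\cite[Thm.\,1.1]{F1}) Let $Y\to S$ be a holomorphic submersion onto a reduced Stein space. Assume that $S$ has a finite stratification such that, over each connected stratum, $Y$ is a holomorphic fibre bundle whose fibre is homogeneous under a complex Lie group. Then the inclusion of holomorphic sections into continuous sections is a weak homotopy equivalence.
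\end{enumerate}
\end{reminders}

\subsection{Liouville pairs}
The \emph{core} of a Liouville manifold $(\widehat N,\lambda)$ is the set of points which do not escape to infinity under the Liouville flow. We present a \emph{Liouville hypersurface} as a compact submanifold $F$ of real codimension two, disjoint from the core, such that $(F,\lambda|_F)$ is a Liouville domain and the flow embeds $F$ in $\partial_\infty\widehat N$. We call $(\widehat N,F)$ a \emph{Liouville pair}. We write $\W(\widehat N,F)$ for the twisted complexes over its partially wrapped Fukaya category.

\begin{reminders}[{\cite[\S1.1, Thms.\,1.5 and 1.13, Cor.\,1.18]{GPS}}]\label{rem:GPS}
Let $\mathfrak c$ and $\mathfrak f$ be the cores of $\widehat N$ and $F$, and let $\R_{>0}\mathfrak f$ be the union of the orbits through $\mathfrak f$.
\begin{enumerate}
\item The category $\W(\widehat N,F)$ is invariant under deformations of Liouville pairs. It depends on $F$ only through the image of $\mathfrak f$ in $\partial_\infty\widehat N$.
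\item The \emph{product stop} in $\widehat N\times\C$ is the part at infinity of $(\mathfrak c\cup\R_{>0}\mathfrak f)\times\R$. If $\widehat N$ and $F$ are generic Weinstein, then $\W(\widehat N,F)$ is finitely generated, and it is equivalent to the category of $\widehat N\times\C$ with the product stop.
\end{enumerate}
\end{reminders}

\begin{construction}\label{con:steinpair}
Let $\Psi$ be strictly plurisubharmonic, with gradient $Z$. A \emph{box} for $\Psi$ is a compact set $N$ given by finitely many inequalities $u_i\le0$, with $Z\cdot u_i>0$ on $N\cap\{u_i=0\}$. After rounding corners, it is a Liouville domain.

A \emph{Stein pair} $(N,F,\Psi)$ consists of a box $N$ for $\Psi$ and a subset $F\subset N$ such that:
\begin{enumerate}
\item $F$ is a box for the restriction of $\Psi$ to a smooth complex hypersurface;
\item there is a real function $u$ with $u|_F=1$ and $Z\cdot u>0$ on $N\cap\{u\ge1\}$.
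\end{enumerate}
By (b), an orbit meets $F$ at most once, is not tangent to it, and then leaves $N$. So a Stein pair defines a Liouville pair, and a family of Stein pairs defines a deformation.

After a small perturbation of $\Psi$, both $N$ and $F$ are Weinstein. Indeed, make $\Psi$ Morse and negative, and let $t$ be the flow coordinate on a collar of the boundary. For suitable nondecreasing $\beta$ and $\chi$, the function $(1-\beta(t))\Psi+\chi(t)$ is a Lyapunov function which is constant on the boundary.
\end{construction}

\begin{observation}\label{obs:shrink}
Let $(N_0,F_0,\Psi)$ and $(N,F,\Psi)$ be Stein pairs with $N_0\subset N$ and $F_0\subset F$. Suppose that $N_0$ contains all the critical points of $\Psi|_N$, and $F_0$ all those of $\Psi|_F$. Then every backward orbit in $N$ enters $N_0$, and likewise for $F$. So the two pairs are deformation equivalent.
\end{observation}

\section{Hessian bundles and the action of quadratic bundles}\label{sec:hessian}

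\subsection{Hessian bundles}
Let $\mathcal C$ be the sheaf of continuous complex functions on $X$, and put $\Otop=\Omega^1_X\otimes\mathcal C$. A \emph{triple} $(T,p,B)$ consists of a topological complex vector bundle $T$, a surjection of $\mathcal C$-modules $p\colon T^\vee\to\Otop$, and a symmetric map $B\colon T\to T^\vee$. An isomorphism of triples is an isomorphism $\theta\colon T\to T'$ with $p\theta^\vee=p'$ and $\theta^\vee B'\theta=B$.

A function $f$ representing $s$ on $V$ defines a triple $(TV|_X,p_V,\Hess f)$, where $p_V$ is the restriction of forms.

\begin{definition}\label{def:hessian}
A \emph{Hessian bundle} is a triple which is locally isomorphic to the triple of a chart. Adding a non-degenerate quadratic bundle $Q$, on whose dual $p$ is zero, gives another Hessian bundle. A \emph{Hessian orientation} is a class of Hessian bundles modulo isomorphism and the addition of trivial quadratic bundles.
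\end{definition}

For a Hessian bundle, $\ker p$ is the image of $B$ as a sheaf, and $\ker B_x=T_xX$. By partitions of unity, maps from a vector bundle lift along surjections of $\mathcal C$-modules. We use this without comment.

\begin{lemma}\label{lem:compare}
Let $(T,p,B)$ be a Hessian bundle. Let $(T',p',B')$ be either a Hessian bundle or the triple of a function representing $s$. Let $\gamma$ be a map from $T'$ to a vector bundle such that $\gamma^\vee$ has image $\ker p'$. If $\theta\colon T'\to T$ satisfies $p'\theta^\vee=p$, then
\[
\theta^\vee B\theta-B'=\gamma^\vee c\,\gamma
\]
for a continuous symmetric $c$. The same holds for families, that is, over $X\times[0,1]$.
\end{lemma}

\begin{proof}
The claim is local, and we may symmetrize $c$ at the end. So let the triples come from a chart $(U,f)$ and a representative $(V,f')$. Choose $\psi\colon V\to U$ extending the identity of $X$. Since $f\circ\psi-f'\in I^2$, the claim holds for $\theta=d\psi$.

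In general, the maps $(\theta-d\psi)^\vee$, $\theta^\vee B$ and $(d\psi)^\vee B$ take values in $\ker p'$, so they factor through $\gamma^\vee$. It remains to write
\[
\theta^\vee B\theta-(d\psi)^\vee B\,d\psi=(\theta-d\psi)^\vee B\theta+(d\psi)^\vee B(\theta-d\psi).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:linearmoser}
Let $(T,p,B)$ be a Hessian bundle.
\begin{enumerate}
\item Let $B'=B+BkB$ with $k$ symmetric, and assume $\ker B'_x=\ker B_x$ for all $x$. Then $(T,p,B')$ is locally isomorphic to $(T,p,B)$.
\item If $k$ is joined to $0$ by a continuous path of such forms, the two triples are globally isomorphic.
\end{enumerate}
\end{lemma}

\begin{proof}
The hypothesis says that $1+kB$ is invertible. For (a), choose a holomorphic branch $\sigma(u)$ of $\sqrt{1+u}$ near $0$ and near the spectrum of $(kB)_x$, with $\sigma(0)=1$. Near $x$, the map $A=\sigma(kB)$ satisfies $A^\vee BA=B(1+kB)$. Moreover $A^\vee-1$ factors through $B$, so $pA^\vee=p$.

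For (b), we may assume that the path $k_t$ is $C^1$ in $t$. Put $B_t=B+Bk_tB$. Then $\dot B_t=B_t\ell_tB_t$, where $\ell_t=(1+k_tB)^{-1}\dot k_t(1+Bk_t)^{-1}$. Solve $\dot A_t=-\frac12\ell_tB_tA_t$ with $A_0=1$. Differentiating shows that $A_t^\vee B_tA_t=B$. Hence $\dot A_t^\vee=-\frac12BA_t^{-1}\ell_t$, and $A_t^\vee-1$ factors through $B$.
\end{proof}

\subsection{Transitivity of the action}
Topological non-degenerate complex quadratic bundles are classified by real vector bundles. So $\widetilde{KO}(X)$ acts on Hessian orientations. The next result is Theorem \ref{A}(c).

\begin{proposition}
Any two Hessian bundles become isomorphic after adding quadratic bundles.
\end{proposition}

\begin{proof}
Given $(T,p,B)$ and $(T',p',B')$, choose $\theta\colon T\to T'$ with $p\theta^\vee=p'$. By Lemma \ref{lem:compare}, $B-\theta^\vee B'\theta=BkB$ with $k$ symmetric. Let $(T'',p'',B'')$ be the sum of $T'$ and the hyperbolic bundle $T^\vee\oplus T$. The map
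\[
\iota=(\theta,\,B,\,\tfrac12kB)\colon T\to T''
\]
satisfies $\iota^\vee B''\iota=B$ and $p\iota^\vee=p''$. It is fibrewise injective, because $\theta$ is the identity on $\ker B_x=T_xX$.

Since $p\iota^\vee B''=0$, we can write $\iota^\vee B''=B\pi$. Then $B(1-\pi\iota)=0$. Adding $(1-\pi\iota)r$ to $\pi$, for any retraction $r$ of $\iota$, we arrange that $\pi\iota=1$. So $T''$ is the orthogonal sum of $T$ and $Q=\ker\pi$, and $p''=(p,0)$. The form on $Q$ is non-degenerate because $B_x$ and $B''_x$ have kernels of the same dimension.
\end{proof}

\section{The Oka principle for global charts}\label{sec:oka}

In this section we prove parts (a) and (b) of Theorem \ref{A}. Fix a closed embedding $X\subset\C^l$, with restriction map $p_0\colon\mathcal C^l\to\Otop$. Since $X$ is affine, some polynomial $f_0$ on $\C^l$ represents $s$.

\subsection{Standard ambient spaces}
A \emph{standard ambient space} is a Stein neighbourhood $V$ of $X$ in the total space of a holomorphic vector bundle $E$, defined on a Stein neighbourhood of $X$ in $\C^l$. The pullback of $f_0$ represents $s$ on $V$. The ideal of $X$ has finitely many global generators $g=(g_1,\dots,g_m)$. We have $TV|_X=\C^l\oplus E$ and $p_V=(p_0,0)$.

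\begin{lemma}\label{lem:standard}
After $l$ stabilizations, every global chart is isomorphic to a chart on a standard ambient space, and every Hessian bundle is isomorphic to one of the form $(TV|_X,p_V,B)$ with $V$ standard.
\end{lemma}

\begin{proof}
Let $(U,f)$ be a global chart, with $U$ Stein. Extend $X\subset\C^l$ to a map $j\colon U\to\C^l$. The shear $(u,z)\mapsto(u,z+j(u))$ takes $X\times0$ to the diagonal copy of $X$ in $U\times\C^l$. Now $U$ is a retract of an open subset of an affine space. So the inclusion $X\subset U$ extends to a map $W\to U$ on a Stein neighbourhood $W$ of $X$ in $\C^l$. Its graph contains the diagonal copy of $X$, and we apply Reminders \ref{rem:stein}(b) to this graph.

Let $(T,p,B)$ be a Hessian bundle. Lifting $p$ through $p_0$, and $p_0$ through $p$, gives shears of $T^\vee\oplus\mathcal C^l$ which take $(p,0)$ to $(p,p_0)$ and then to $(0,p_0)$. Finally, extend $T$ to a holomorphic bundle on a Stein neighbourhood of $X$ in $\C^l$.
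\end{proof}

\begin{construction}
Let $V$ be standard. For a holomorphic function $c$ on $V$ with values in the space $\mathrm{Sym}_m$ of symmetric matrices, put
\[
f_c=f_0+\tfrac12\sum c_{ab}\,g_ag_b .
\]
Every representative of $s$ on $V$ has this form. Its Hessian along $X$ is
\[
B_c=\Hess f_0+(dg)^\vee c\,dg,
\]
a formula which also makes sense for continuous $c$. We set
\[
Y=\{(x,c)\in X_\red\times\mathrm{Sym}_m\ :\ \ker (B_c)_x=T_xX\}.
\]
By Lemma \ref{lem:criterion}, $f_c$ is a chart near $x$ exactly when $(x,c(x))\in Y$.
\end{construction}

\begin{lemma}\label{lem:Y}
The map $Y\to X_\red$ satisfies the hypotheses of Reminders \ref{rem:stein}(d).
\end{lemma}

\begin{proof}
By Lemma \ref{lem:criterion}, applied with the constant matrix $c$ as parameter, $Y$ is open in $X_\red\times\mathrm{Sym}_m$. Stratify $X_\red$ by finitely many smooth strata on which $\dim T_xX$ is constant. On a stratum, $\mathcal N=TV/\ker dg$ is a holomorphic bundle, say of rank $k$, and $dg$ embeds it in $\C^m$. The form $\Hess f_0$ descends to $\mathcal N$ because $df_0$ vanishes on $X$. So $c\mapsto B_c$ is a surjective affine bundle map onto $\mathrm{Sym}^2\mathcal N^\vee$, and $Y$ is the preimage of the non-degenerate forms. It is therefore a bundle with fibre $\mathrm{GL}_k/\mathrm O_k\times\C^d$ for some $d$.
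\end{proof}

\subsection{Existence}
\begin{proof}[Proof of Theorem \ref{A}(a)]
By Lemma \ref{lem:standard}, the orientation is represented by a Hessian bundle $(TV|_X,p_V,B)$ with $V$ standard. Lemma \ref{lem:compare} with $\theta=1$ gives $B=B_c$ for a continuous section $c$ of $Y$. By Lemma \ref{lem:Y}, $c$ is homotopic to a holomorphic section $c'$. Extend $c'$ to $V$. Then $f_{c'}$ is a global chart on a neighbourhood of $X$. Since $(dg)^\vee$ factors through $B$, Lemma \ref{lem:linearmoser}(b) shows that its Hessian bundle is isomorphic to the given one.
\end{proof}

\subsection{Uniqueness}
\begin{proof}[Proof of Theorem \ref{A}(b)]
After stabilizing, the two charts $f$ and $f'$ live on standard ambient spaces, given by bundles $E$ and $E'$. Their Hessian bundles are identified with a single $(T,p,B)$.

\step{1} We put both charts on the same ambient space. The two standard structures give fibrewise injections $\iota_0,\iota_1\colon\mathcal C^l\to T^\vee$ with $p\iota_i=p_0$, each with a complement contained in $\ker p$. Stabilize $l$ more times. The piecewise linear path
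\[
(\iota_0,0),\quad(\iota_0,1),\quad(\iota_1,1),\quad(\iota_1,0)
\]
consists of fibrewise injections $\iota_t\colon\mathcal C^l\to T^\vee\oplus\mathcal C^l$ compatible with the maps to $\Otop$.

Over $X\times[0,1]$, choose a complement $\mathcal E^\vee$ of the image of $\iota_t$ which lies in the kernel of $(p,0)$. One exists: take any complement, lift its map to $\Otop$ through $p_0$, and subtract. Such complements form an affine space, so we can prescribe $\mathcal E=E\oplus\C^l$ at one end and $\mathcal E=E'\oplus\C^l$ at the other.

A trivialization of $\mathcal E$ along $[0,1]$ identifies these two bundles. By Reminders \ref{rem:stein}(c) we may choose it so that the identification extends holomorphically to a neighbourhood of $X$ in $\C^l$. The two stabilized charts are now functions $f_{c_0}$ and $f_{c_1}$ on one standard ambient space $V$. Their Hessians are joined by a family of Hessian bundles $(TV|_X,p_V,B_t)$.

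\step{2} By Lemma \ref{lem:compare} in families, $B_t=B_{c(t)}$ for a path $c(t)$ of continuous sections of $Y$. Two sections defining the same form are joined by a segment in $Y$. So $c_0$ and $c_1$ are homotopic as continuous sections. By Lemma \ref{lem:Y}, they are homotopic through holomorphic sections.

Let $K$ be the intersection of $X$ with a large closed ball. Since $Y$ is open, we can replace this homotopy by a piecewise linear one which stays in $Y$ over $K$, and extend its vertices to $V$. So it is enough to treat a segment
\[
f_t=f+t\sum a_{bd}\,g_bg_d,\qquad t\in[0,1],
\]
consisting of charts near $K$.

\step{3} We conclude by Moser's argument. By Lemma \ref{lem:criterion}, the derivatives of $f_t$ along $V$ generate $I$ on a Stein neighbourhood of $K\times[0,1]$ in $V\times\C$. So $g_d=v_d(f_t)$ for holomorphic vector fields $v_d$ on $V$ depending on $t$. The field $-\sum a_{bd}\,g_bv_d$ has coefficients in $I$. Its flow $\psi_t$ is therefore defined near $K$ for $t\in[0,1]$, and it is the identity on the complex space $X$. By construction $f_t\circ\psi_t=f$.
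\end{proof}

\section{The Milnor pair of a global chart}\label{sec:tubes}

Fix a global chart $(U,f)$. Note that $df\ne0$ wherever $f\neq0$.

\subsection{Admissible functions}
Let $U_0\subset U$ be open and relatively compact. Let $\Phi$ be strictly plurisubharmonic near $\overline U_0$ and positive on $\partial U_0$. Sets defined by inequalities will be taken inside $\overline U_0$, and norms with respect to $h=h_\Phi$. Put
\[
|\partial\Phi|_f=\inf_{\lambda\in\C}\|\partial\Phi-\lambda\,df\|.
\]
This is the norm of $\partial\Phi$ on $\ker df$.

\begin{definition}
The function $\Phi$ is \emph{admissible} if there is $c>0$ such that $|\partial\Phi|_f\ge c$ on $\{|\Phi|\le c,\ |f|\le c\}$.
\end{definition}

At each point let $e$ be the shortest vector with $df(e)=f$. By \L ojasiewicz's gradient inequality,
\[
\epsilon(\delta):=\sup\{\|e\|:\ |f|\le2\delta\}\longrightarrow0\qquad\text{as }\delta\to0 .
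\]
All the gradients that we need are controlled by one estimate.

\begin{lemma}\label{lem:estimate}
Fix $b_0>0$. Let $\delta$ be small, $C\ge1$, $\theta\in[0,1]$ and $|b|\le b_0$. At a point where $|f|\le2\delta$, let $Z$ be a vector such that, for all $v$,
\begin{equation}\label{eq:gradient}
h(v,Z)+C\,df(v)\,\overline{(df(Z)-\theta f)}=\partial\Phi(v)+b\,df(v).
\end{equation}
Then, with constants depending only on $\Phi$, $f$ and $b_0$:
\begin{enumerate}
\item $df(Z)=\theta f+O(C^{-1/2})$;
\item $\Re\partial\Phi(Z)\ge|\partial\Phi|_f^2-O(\epsilon(\delta)+C^{-1/2})$;
\item if $Z=0$, then $\theta C|f|^2=O(\epsilon(\delta))$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vector $Y=Z-\theta e$ satisfies
\[
h(v,Y)+C\,df(v)\overline{df(Y)}=\beta(v),\qquad \beta:=\partial\Phi+b\,df-\theta\,h(\cdot,e),
\]
and $\beta$ is bounded. Taking $v=Y$ gives $\|Y\|^2+C|df(Y)|^2=\beta(Y)$. So $Y$ is bounded and (a) holds. Taking $v\in\ker df$ gives $\|Y\|\ge|\partial\Phi|_f-\epsilon(\delta)$. Since $\partial\Phi(Z)=\beta(Y)+O(\epsilon(\delta)+C^{-1/2})$ and $\beta(Y)\ge\|Y\|^2$, we get (b). For (c), put $v=e$ in \eqref{eq:gradient}.
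\end{proof}

\begin{construction}\label{con:tube}
Let $\Phi$ be admissible. Its \emph{tube} is
\[
N=\{\Phi\le0,\ |f|\le\delta\},\qquad F=\{\Phi\le0,\ f=\delta\},\qquad\Psi=\Phi+C|f|^2 .
\]
The gradient of $\Psi$ satisfies \eqref{eq:gradient} with $\theta=1$ and $b=0$. So $N$ is a box when $\delta$ is small and $C\delta^2$ is large. By admissibility, $F$ is a box for $\Psi|_F$. Taking $u=|f|^2/\delta^2$ shows that the tube is a Stein pair.

The bounds on $\delta$ and $C\delta^2$ can be chosen uniformly in a compact family of admissible functions. So the deformation class of the tube does not depend on $(\delta,C)$, and it is constant along paths of admissible functions.
\end{construction}

\subsection{The characteristic cone}
The function $f$ is transcendental, so we must control its behaviour at infinity in terms of $X$.

\begin{definition}
Let $g$ be local generators of $I$, and let $x\in X$. We denote by $\Lambda_x\subset T_x^*U$ the set of limits of covectors
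\[
\lambda_k\,df(y_k)+\textstyle\sum_a\mu_{k,a}\,dg_a(y_k),\qquad\text{where }y_k\to x\text{ and }|\mu_k|\,|g(y_k)|\to0 .
\]
\end{definition}

\begin{observation}\label{obs:intrinsic}
If $g'=Ag$ is another set of generators, then $|g'|$ and $|g|$ are comparable and $dg'=A\,dg+O(|g|)$. So $\Lambda_x$ does not depend on $g$. It is stable under adding multiples of the $dg_a(x)$, so it is the preimage of a subset $\overline\Lambda_x\subset T_x^*X$.

Stabilization does not change $\overline\Lambda_x$. For one inclusion take $z=0$, and for the other discard the $dz$-component. By Reminders \ref{rem:dcrit}(b), the set $\overline\Lambda=\bigcup_x\overline\Lambda_x$ depends only on $(X,s)$. It can be computed in finitely many algebraic charts, so it is semialgebraic.
\end{observation}

The next proof combines a standard isotropy argument of microlocal geometry \cite[Ch.\,VIII]{KS} with Durfee's comparison of rug functions \cite{Dur}.

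\begin{lemma}\label{lem:infinity}
Let $j$ and $j'$ be algebraic closed embeddings of $X$ in affine spaces, and put $\varphi_t=(1-t)|j|^2+t|j'|^2$. There is a number $r_0$ such that $\partial\varphi_t(x)\notin\overline\Lambda_x$ whenever $t\in[0,1]$ and $\varphi_t(x)\ge r_0$.
\end{lemma}

\begin{proof}
Suppose not. Curve selection gives a semialgebraic curve $(x(\sigma),t(\sigma))$ with $x(\sigma)\to\infty$ and $\partial\varphi_t(x)\in\overline\Lambda_x$. The functions $|j|^2$ and $|j'|^2$ are proper, so both eventually have positive derivative along the curve. Thus $\langle\partial\varphi_t,x'\rangle\ne0$ for large $\sigma$. Restrict to an interval of such $\sigma$ which maps to one algebraic chart, and lift $\partial\varphi_t$ to a semialgebraic curve $\xi(\sigma)\in\Lambda_{x(\sigma)}$. We will show that $\langle\xi,x'\rangle$ vanishes somewhere.

Choose semialgebraic functions $y,\lambda,\mu$ of $(\sigma,\tau)$, for small $\tau>0$, such that
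\[
|y-x(\sigma)|+|\lambda\,df(y)+\mu\,dg(y)-\xi(\sigma)|+|\mu|\,|g(y)|\le\tau .
\]
We use Puiseux's theorem with parameters \cite{Paw}. After shrinking the interval and replacing $\tau$ by a power, $y$ is real analytic up to $\tau=0$. After shrinking again, each of $f(y)$ and $g_a(y)$ is either zero or a positive power of $\tau$ times a unit. Hence $\partial_\sigma g$ and $\tau\partial_\tau g$ are $O(|g|)$. Similarly $\partial_\sigma f=O(|f|)$, and $\tau\partial_\tau f=(a+o(1))f$ with $a>0$.

Pair the bounded covector $\lambda\,df+\mu\,dg$ with $\tau\partial_\tau y$, which tends to $0$. This gives $\lambda f\to0$. Pairing it with $\partial_\sigma y$ then gives $\langle\xi,x'\rangle=0$.
\end{proof}

\subsection{Standard functions}
Choose an algebraic closed embedding $j$ of $X$. Let $r_0(j)$ be given by Lemma \ref{lem:infinity} with $j'=j$, and let $r\ge r_0(j)$. Near $K=X\cap\{|j|^2\le r\}$, extend $j$ holomorphically to $U$ and choose finitely many generators $g$ of $I$. The map $(j,g)$ is an immersion near $K$. So the \emph{standard function}
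\[
\Phi=|j|^2+\kappa|g|^2-r
\]
is strictly plurisubharmonic near the closure of a small neighbourhood $U_0$ of $K$. It is positive on $\partial U_0$ for large $\kappa$.

\begin{proposition}\label{prop:admissible}
Let $(j,g)$ and $(j',g')$ be two such choices, defined near a sufficiently large compact set. Let $\varphi_t$ and $r_0$ be as in Lemma \ref{lem:infinity}, put $\rho_t=(1-t)|g|^2+t|g'|^2$, and fix $r_1\ge r_0$. There is a number $\kappa_0$ such that, for all $\kappa\ge\kappa_0$, $t\in[0,1]$, $r\in[r_0,r_1]$ and $C\ge0$:
\begin{enumerate}
\item $\Phi=\varphi_t+\kappa\rho_t-r$ is admissible for $f$;
\item $\widetilde\Phi=\Phi+\kappa|z|^2+C|f|^2$ is admissible for $\tilde f=f+z^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove (b). The proof of (a) is obtained by deleting the terms in $z$ and $C$.

If $\widetilde\Phi$ is not admissible, there is a point $y$ with $\widetilde\Phi(y)=\tilde f(y)=0$ such that $\partial\widetilde\Phi(y)$ is a limit of covectors $\lambda_k\,d\tilde f(y_k)$ with $y_k\to y$. If $y\in X\times0$, then $\varphi_t(y)=r$ and $\partial\varphi_t(y)\in\Lambda_y$, which Lemma \ref{lem:infinity} excludes. So $d\tilde f(y)\ne0$, and $\partial\widetilde\Phi=\lambda\,d\tilde f$ at $y$.

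These conditions are semianalytic in the variables $\big(y,t,r,\kappa^{-1},(1+C)^{-1}\big)$, which range over a bounded set. If they hold for arbitrarily large $\kappa$, curve selection gives an analytic arc of solutions, with parameter $\sigma$, along which $\kappa\to\infty$ as $\sigma\to0$. Since $\kappa(\rho_t+|z|^2)\le r_1$, we have $y(0)\in X\times0$. Since $\tilde f$ vanishes along the arc, $\partial\widetilde\Phi(y')=0$. Taking real parts,
\[
d\varphi_t(y')+\kappa(1-t)\,(|g|^2)'+\kappa t\,(|g'|^2)'+\kappa\,(|z|^2)'+C\,(|f|^2)'=0 .
\]
Each function $u$ in brackets is analytic in $\sigma$ and vanishes to order at least two at $0$. So $u'\ge u/\sigma\ge 0$ for small $\sigma>0$. The first term is bounded, so
\[
\kappa\rho_t+\kappa|z|^2+C|f|^2=O(\sigma).
\]
It follows that $\varphi_{t(0)}(y(0))\ge r_0$. The $U$-component of $\partial\widetilde\Phi=\lambda\,d\tilde f$ reads
\[
\partial\varphi_t=(\lambda-C\bar f)\,df-\kappa(1-t)\textstyle\sum\bar g_a\,dg_a-\kappa t\sum\bar g'_a\,dg'_a .
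\]
Since $|g|$ and $|g'|$ are comparable and $\kappa\rho_t\to0$, the limit of this covector lies in $\Lambda_{y(0)}$. This contradicts Lemma \ref{lem:infinity}.
\end{proof}

\begin{definition}
The \emph{Milnor pair} of $(U,f)$ is the tube of a standard function with $\kappa$ large.
\end{definition}

\begin{observation}\label{obs:compact}
By Proposition \ref{prop:admissible}(a), the deformation class of the Milnor pair does not depend on $r$, $\kappa$, $j$ or $g$. By Observation \ref{obs:intrinsic}, the number $r_0(j)$ does not depend on the chart. So there is a compact set $K\subset X$ such that any two global charts which are isomorphic near $K$ have deformation equivalent Milnor pairs.
\end{observation}

\section{Kn\"orrer periodicity for Milnor pairs}\label{sec:knorrer}

The goal of this section is the following.

\begin{theorem}\label{thm:knorrer}
The Milnor pairs of $(U,f)$ and of $(U\times\C,f+z^2)$ have equivalent partially wrapped Fukaya categories.
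\end{theorem}

A fibre of $f+z^2$ is a double cover of $U$, branched along a fibre of $f$. We first study such covers for an arbitrary Liouville pair. We then deform the Milnor pair of $f+z^2$ into one of them.

\subsection{Branched double covers}
Let $(\widehat N,F)$ be a Liouville pair of real dimension $2n$, with Liouville form $\lambda$ and Liouville field $\xi$.

\begin{definition}\label{def:equation}
An \emph{equation} for $F$ consists of a Liouville domain $N$ with completion $\widehat N$ and a smooth complex function $w$ near $N$, such that:
\begin{enumerate}
\item $\Re(w-\xi\cdot w)>0$;
\item $0$ is a regular value of $w$ and of $w|_{\partial N}$, we have $F=N\cap w^{-1}(0)$, and $dw$ preserves the orientation of the symplectic normal bundle of $F$.
\end{enumerate}
We put $\widetilde F_w=\{z^2=w\}\subset N\times\C$.
\end{definition}

Write $\lambda_\C=\frac12(x\,dy-y\,dx)$, where $z=x+iy$. The first half of the next proof is the usual construction of contact branched covers \cite{Gei}.

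\begin{lemma}\label{lem:cover}
For small $\eta>0$, the cover $\widetilde F_w$ is a Liouville hypersurface of $(\widehat N\times\C,\lambda+\eta\lambda_\C)$. The bound on $\eta$ is uniform in compact families of equations.
\end{lemma}

\begin{proof}
On $\widetilde F_w$ we have
\[
(d\lambda+\eta\,d\lambda_\C)^n=(d\lambda)^n+n\eta\,(d\lambda)^{n-1}\wedge d\lambda_\C .
\]
The first term is nonnegative, and positive where $z\ne0$. The second is positive near $z=0$, because $F$ is symplectic. So the sum is positive for small $\eta$.

On the boundary, the contact volume form is $\lambda\wedge(d\lambda)^{n-1}+\eta\,\alpha$, where $\alpha=(n-1)\,\lambda\wedge(d\lambda)^{n-2}\wedge d\lambda_\C$ along $z=0$. It is positive for the same reason, because $\partial F$ is contact. So $\widetilde F_w$ is a Liouville domain.

By Definition \ref{def:equation}(a), the function $e^{-\sigma}\Re w$ has negative derivative along the orbits of $\xi$ in $N$, where $\sigma$ is the time. In particular $\Re w>0$ on the core, so $\widetilde F_w$ misses the core of $\widehat N\times\C$. Along the orbits in $N\times\C$, the function $e^{-\sigma}\Re(z^2-w)$ has positive derivative. So each orbit meets $\widetilde F_w$ at most once, and is not tangent to it.
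\end{proof}

\begin{construction}\label{con:stdeq}
Enlarge $F$ slightly to $F^+$. Choose a contact form at infinity for which $F^+$ lies in the level $q=1$ of the symplectization coordinate $q$, and put $q=0$ on the core $\mathfrak c$. The Reeb flow gives an open set
\[
\mathcal O=F^+\times(-t_0,t_0)_t\times(0,\infty)_q,\qquad\lambda=q(\lambda_F+dt),\qquad\xi=q\,\partial_q .
\]
Choose smooth functions $\chi$ and $\chi_1$ of $q$ with $(\chi,\chi_1)=(1,0)$ for $q\le\frac14$, with $(\chi,\chi_1)=(1-q,1)$ for $q\ge\frac12$, and with $\chi$ nonincreasing. On $\{q<\frac14\}\cup\mathcal O$ put
\[
w_1=\chi(q)-i\,t\,\chi_1(q).
\]
Let $\mathfrak S=\mathfrak c\cup(F\times0\times(0,1])$. Choose a positive function $H_1$ on $\partial_\infty\widehat N$ such that $F=F^+\cap\{H_1\ge1\}$, the value $1$ is regular for $H_1|_{F^+}$, and $N_1=\{q\le H_1\}$ lies in a small neighbourhood of $\mathfrak S$. Then $(N_1,w_1)$ is an equation for $F$, which we call \emph{standard}. The construction can be carried out along a deformation of Liouville pairs.
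\end{construction}

\begin{lemma}\label{lem:stdeq}
Every equation can be deformed to a standard one. For a standard equation and small $\eta$, the core of $\widetilde F_{w_1}$ maps onto the product stop.
\end{lemma}

\begin{proof}
Let $(N,w)$ be an equation, with $N=\{q\le H\}$, and take $F^+\subset w^{-1}(0)$. Near $\mathfrak S$, first move $\Im w$ linearly to $\Im w_1$, and then move $\Re w$ linearly to $\Re w_1$. Definition \ref{def:equation}(a) holds throughout. As in the previous proof, it forces the real part to be positive on $\mathfrak S\setminus F$, and to have negative $q$-derivative on $F$. The latter fact shows that the normal derivative along $F$ stays invertible and orientation preserving.

So, in a small neighbourhood of $\mathfrak S$, all these functions have zero set $F^+$. Choose $N_1$ inside this neighbourhood. The required deformation first moves $H$ linearly to $H_1$, and then moves $w$ to $w_1$.

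We now compute the core. Over $\{q\le\frac14\}$ the cover consists of the two sheets $z=\pm1$, and its Liouville field is $\xi$. So a forward orbit which stays in $\widetilde F_{w_1}$ either lies in $\mathfrak c\times\{\pm1\}$, or enters the part over $\mathcal O\cap\{q>\frac14\}$ and remains there.

Apply the Liouville flow of $F$ for time $\log q$. This identifies the part over $\mathcal O$ with a subset of $\widehat F\times\Gamma$, where $\Gamma$ is the surface $\{z^2=w_1(t,q)\}$. The Liouville form becomes the sum of $\lambda_{\widehat F}$ and $q\,dt+\eta\lambda_\C$. So the Liouville field splits, and a bounded orbit has its first coordinate in the core $\mathfrak f$ of $F$.

On $\Gamma\cap\{\frac14\le q\le\frac12\}$ the field is close to $q\,\partial_q$ when $\eta$ is small. So a bounded orbit reaches $\{q>\frac12\}$ and remains there. In that region $q=1-x^2+y^2$ and $t=-2xy$, and the field is
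\[
\frac{(\eta/2-2q)\,x\,\partial_x+(\eta/2+2q)\,y\,\partial_y}{4|z|^2+\eta}.
\]
Thus $|y|$ grows exponentially unless $y=0$. The arc $\{t=0,\ z\in\R\}$ of $\Gamma$ is invariant, because the Liouville form vanishes on it. So the core is the compact invariant set
\[
(\mathfrak c\times\{\pm1\})\ \cup\ \big(\mathfrak f\times\{t=0,\ 0<q\le1,\ z=\pm\sqrt{\chi(q)}\}\big).
\]
The quantity $z^2/q$ is constant on the orbits of $\widehat N\times\C$, and it takes every value in $[0,\infty)$ on the second piece. So this set maps onto the product stop.
\end{proof}

\subsection{Deforming the potential}
\begin{proof}[Proof of Theorem \ref{thm:knorrer}]
Let $\Phi=|j|^2+\kappa|g|^2-r$ be a standard function with $\kappa\ge\kappa_0$, and let $c$ be its constant of admissibility. Choose $\delta$ small, and then $C$ with $C\delta^2$ large. Put
\[
N=\{\Phi\le0,\ |f|\le\tfrac32\delta\},\qquad F=N\cap\{f=\delta\},\qquad\Psi=\Phi+C|f|^2 .
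\]
This is a Stein pair, and it defines the Milnor pair of $(U,f)$ by Observation \ref{obs:shrink}. For $D\ge0$ and $0<a\le\delta$, put
\[
\widetilde N=N\times\{|z|^2\le3\delta\},\qquad\widetilde F_a=\widetilde N\cap\{\tilde f=a\},\qquad\Psi_D=\Psi+\kappa|z|^2+D|\tilde f|^2 .
\]

\step{1} \emph{$\widetilde N$ is a box for every $\Psi_D$.} Write the gradient of $\Psi_D$ as $Z_D=(Z,Z_z)$, and put
\[
E=df(Z)-f,\qquad\nu=\frac{\kappa}{\kappa+4D|z|^2}\in(0,1].
\]
Testing the defining equation of $Z_D$ on $\partial_z$ gives $(\kappa+4D|z|^2)Z_z=\kappa z+2D\bar z(z^2-E)$. Hence
\begin{equation}\label{eq:ZD}
Z_D\cdot z^2=(1+\nu)z^2-(1-\nu)E,\qquad Z_D\cdot\tilde f=\tilde f+\nu(z^2+E).
\end{equation}
Testing it on $v\in TU$ then gives
\[
h(v,Z)+(C+D\nu)\,df(v)\,\overline E=\partial\Phi(v)-D\nu\bar z^2\,df(v).
\]
This is \eqref{eq:gradient} with $C+D\nu$ in place of $C$, with $\theta=1$ and with $|b|\le\kappa/4$. By Lemma \ref{lem:estimate}, $E=O((C+D\nu)^{-1/2})$. In particular $|E|<\delta/4$, uniformly in $D$. Also $Z_D\cdot\Phi>0$ where $\Phi\ge-c$. So $Z_D$ points outwards along all three faces of $\widetilde N$.

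\step{2} \emph{$\widetilde F_a$ is a box for the restriction of $\Psi_D$.} Up to a constant, this restriction does not depend on $D$. The hypersurface does not meet the face $|z|^2=3\delta$. Where $z\ne0$, project it to $U$, so that $dz=-df/2z$. The gradient then satisfies \eqref{eq:gradient} with
\[
C'=C+\frac{\kappa}{4|z|^2}\ \text{ in place of }C,\qquad\theta=C/C',\qquad b=-\frac{\kappa\bar z}{2z}.
\]
By Lemma \ref{lem:estimate}(b), its derivative on $\Phi$ has a positive lower bound where $\Phi\ge-c$. This extends to $z=0$ by continuity. On the face $|f|=\frac32\delta$ we have $|z|^2\ge\delta/2$, so $\theta\ge\frac12$. By Lemma \ref{lem:estimate}(a), the gradient points outwards there as well.

\step{3} \emph{A path of Stein pairs.} We check Construction \ref{con:steinpair}(b) with $u=\Re\tilde f/a$. First let $a=\delta$. Where $u\ge1$ we have $\Re z^2\ge-\delta/2$. So \eqref{eq:ZD} gives $\Re(Z_D\cdot\tilde f)>\delta/4$ there, for every $D\ge0$.

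Next, $\nu|z|^2\le\kappa/4D$ and $\nu E=O(D^{-1/2})$. So, for any $a_0>0$ and $D_0$ large, the condition holds for $D=D_0$ and all $a\in[a_0,\delta]$. We obtain a path of Stein pairs from $(\widetilde N,\widetilde F_{a_0},\Psi_{D_0})$ to $(\widetilde N,\widetilde F_\delta,\Psi_0)$.

\step{4} \emph{The path starts at the Milnor pair of $\tilde f$.} By Proposition \ref{prop:admissible}(b), the function $\widetilde\Phi=\Phi+\kappa|z|^2+C|f|^2$ is joined through admissible functions to the standard function $\Phi+\kappa|z|^2$. For $a_0$ small and $D_0$ large, its tube is
\[
\big(\{\widetilde\Phi\le0,\ |\tilde f|\le a_0\},\ \{\widetilde\Phi\le0,\ \tilde f=a_0\},\ \Psi_{D_0}\big).
\]
It lies in $(\widetilde N,\widetilde F_{a_0})$, because $\widetilde\Phi\le0$ forces $f=O(C^{-1/2})$.

Consider a critical point of $\Psi_{D_0}$ on $\widetilde N$ or on $\widetilde F_{a_0}$. By Steps 1 and 2, $\Phi<-c$ there. We have $C|f|^2=O(\epsilon(\delta))$ by Lemma \ref{lem:estimate}(c), except at points of $\widetilde F_{a_0}$ with $z=0$, where $C|f|^2=Ca_0^2$. Also $\kappa|z|^2\le3\kappa\delta$. So $\widetilde\Phi<0$, provided $\delta$ and then $a_0$ were chosen small. At a critical point on $\widetilde N$ we have in addition $\tilde f=O(D_0^{-1/2})$, by \eqref{eq:ZD}. Thus all the critical points lie in the tube, and Observation \ref{obs:shrink} applies.

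\step{5} \emph{The path ends at a branched cover.} For $D=0$, the completion of $\widetilde N$ is the product $\widehat N\times\C$. The estimates above remain valid as the coefficient of $|z|^2$ decreases from $\kappa$ towards $0$.

Put $w=1-f/\delta$, and round the corners of $N$, which are disjoint from $F$. Since $\xi\cdot f=\frac12f+O(C^{-1/2})$ and $|f|\le\frac32\delta$, we have $\Re(w-\xi\cdot w)>0$. So $(N,w)$ is an equation for $F$. After rescaling $z$, the hypersurface $\widetilde F_\delta$ becomes $\widetilde F_w$.

Deform $w$ to a standard equation. Then deform $(\widehat N,F)$ to a generic Weinstein pair, carrying the standard equation along. By Lemmas \ref{lem:cover} and \ref{lem:stdeq}, we have deformed the Milnor pair of $\tilde f$ to a Liouville pair whose hypersurface has the product stop as its core. Reminders \ref{rem:GPS} complete the proof.
\end{proof}

\subsection{Proof of Theorem \ref{B}}\label{sec:proofB}
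By Theorem \ref{A}(a), the class $o$ contains a global chart. By Theorem \ref{A}(b) and Observation \ref{obs:compact}, any two such charts have stabilizations with deformation equivalent Milnor pairs. By Theorem \ref{thm:knorrer}, the two charts have equivalent categories. Finite generation is Reminders \ref{rem:GPS}(b).

A trivialization of $K_X$ trivializes $K_U^{\otimes2}$ near $X$, uniquely up to homotopy on a smaller neighbourhood. This is compatible with isomorphisms and stabilizations of charts. So it defines $\Z$-gradings which all the equivalences above respect.

Part (a) holds by construction. For (b), write $\mathcal P=(R\Gamma_{\{\Re f\le0\}}\Z)|_{f^{-1}(0)}[\dim U]$, see \cite[Ch.\,VIII]{KS}. The sets $W_\eta=\{\Phi<\eta,\ |f|<\eta\}$ form a basis of neighbourhoods of $\{\Phi\le0,\ f=0\}$. Since $\mathcal P$ is supported on $X$,
\[
H^k(X\cap\{|j|^2\le r\},\mathcal P)=\varinjlim_\eta H^{k+\dim U}(W_\eta,\ W_\eta\cap\{\Re f>0\}).
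\]
By admissibility, $f$ is a locally trivial fibration of $\{\Phi\le\eta\}$ over a small punctured disc. Also $\Phi$ has no critical points on its fibres near $\Phi=0$. Using this and the flow of Construction \ref{con:tube}, the transition maps are isomorphisms for small $\eta$, and each pair is homotopy equivalent to $(N,F)$. Finally, $\mathcal P$ is constructible for an algebraic stratification. So the left side is $H^k(X,\mathcal P)$ for large $r$.

For (c), Lazarev \cite[Thm.\,1.4 and its version with stops]{Laz} constructs a surjection $H^n(N,F;\Z)\to K_0(\W(\widehat N,F))$ for every Weinstein pair of real dimension $2n$. Combine it with (b). \qed

\section{Application: Lagrangian intersections and \texorpdfstring{$3$}{3}-manifolds}\label{sec:applications}

\subsection{Lagrangian intersections}
Let $L_1$ and $L_2$ be smooth Lagrangian subvarieties of a smooth symplectic variety $\M$. The intersection $X=L_1\cap L_2$ is an algebraic d-critical locus \cite{PTVV,BBJ}. Analytic charts are obtained as follows \cite{Bus}. Identify $\M$ locally with $T^*L_1$ in such a way that $L_2$ is the graph of $df$. Then $(L_1,f)$ is a chart. Moreover $K_X$ is the restriction of $K_{L_1}\otimes K_{L_2}$.

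For a vector bundle $E$, let $H(E)=E\oplus E^\vee$ with its standard symplectic form. The following criterion is the analogue of the Giroux--Latour condition. The linear algebra in its proof is that of Ranicki's formations \cite{Ran}.

\begin{proposition}\label{prop:lagrangian}
Assume that $X$ is affine. Assume also that, for some topological vector bundle $K$ on $X$, the Lagrangian subbundles $TL_1\oplus K$ and $TL_2\oplus K$ of $S=T\M|_X\oplus H(K)$ are homotopic. Then $X$ admits a Hessian orientation.
\end{proposition}

\begin{proof}\leavevmode
\step{1} Enlarging $K$, we may assume that $A=TL_1\oplus K$ is trivial, so that $S=H(A)$. The homotopy lifts to the symplectic group. So $TL_2\oplus K=\gamma A$ for a null-homotopic map $\gamma$ from $X$ to that group.

By the theorem of Ivarsson, Kutzschebauch and L\o w \cite{IKL}, valid on any finite-dimensional normal space, $\gamma$ is a finite product of continuous block unitriangular symplectic matrices. Each factor fixes $A$ or $A^\vee$. Apply the partial products to the pair $\{A,A^\vee\}$. This gives a chain of Lagrangian subbundles
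\[
TL_1\oplus K=A_0,\ A_1,\ \dots,\ A_k=TL_2\oplus K,\qquad k\geq 1,
\]
in which consecutive terms are transverse.

\step{2} Write $S=A_i\oplus A_{i+1}=H(A_i)$. A \emph{generating form} for $A_k$ is a quadratic form on $A_i\oplus E$, for some bundle $E$, whose graph in $S\oplus H(E)$ is transverse to $E^\perp$ and reduces to $A_k$ in $E^\perp/E=S$. One exists for $i=k-1$: take $E=A_k$ and the pairing.

We pass from $i$ to $i-1$ in two moves. Exchanging the roles of $A_i$ and $A_{i+1}$ is a Legendre transform: it adds $A_i$ to $E$, and adds the pairing to the form, up to sign. Replacing $A_{i+1}$ by the other complement $A_{i-1}$ of $A_i$ adds a quadratic form on the base. So there is a generating form for $i=0$.

Let $\Gamma$ be its graph. The Lagrangians $A_0\oplus E$ and $\Gamma$ have the common Lagrangian complement $(A_0\oplus E)^\vee$. Choose a subbundle $E'\subset\Gamma$ which projects isomorphically to $E^\vee$, and split off the symplectic subbundle $E\oplus E'$. This identifies the two Lagrangians with $A_0\oplus E$ and $A_k\oplus E^\vee$. Both contain $K$. Reducing by $K$, we find that
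\[
T=TL_1\oplus E\qquad\text{and}\qquad TL_2\oplus E^\vee
\]
have a common Lagrangian complement in $T\M|_X\oplus H(E)$.

\step{3} Using this complement, $TL_2\oplus E^\vee$ is the graph of a symmetric map $B\colon T\to T^\vee$. Let $p$ be the composite $T^\vee\to T^*L_1\to\Otop$. Locally, a chart $(L_1,f)$ and a non-degenerate form on $E$ give a second common complement. Its form $B_0$ is the Hessian of a stabilization of that chart.

The first complement is the graph of a symmetric map $k$ over the second. So $B=B_0(1-kB_0)^{-1}=B_0+B_0k'B_0$, where $k'=k(1-B_0k)^{-1}$ is symmetric. The forms $B$ and $B_0$ have the same kernels. By Lemma \ref{lem:linearmoser}(a), $(T,p,B)$ is a Hessian bundle.
\end{proof}

\subsection{Representations of \texorpdfstring{$3$}{3}-manifold groups}\label{sec:three}
We recall the Lagrangian description of $R$, which is given in \cite{AM} for $n=2$.

\begin{construction}
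Let $M=M_1\cup_\Sigma M_2$ be a Heegaard splitting of genus $g$, and let $\Sigma'$ be the connected sum of $\Sigma$ with a torus. Put $G=\mathrm{SL}_n$, and let $\zeta$ be a primitive $n$-th root of unity. The group $\mathrm{PGL}_n$ acts freely by conjugation on
\[
\Big\{(a_i,b_i)_{0\le i\le g}\in G^{2g+2}\ :\ \prod[a_i,b_i]=\zeta\Big\}.
\]
The quotient $\M$ is a smooth affine variety. It carries a universal family of flat adjoint bundles $\mathrm{ad}$ on $\Sigma'$, with $H^0=H^2=0$. Its tangent bundle is $H^1(\Sigma';\mathrm{ad})$, and $\int\mathrm{tr}(\alpha\wedge\beta)$ is a symplectic form.

The pairs $(a_0,b_0)$ with commutator $\zeta$ form a single free orbit. Fix a unitary one. Let $L_i\subset\M$ consist of the points given by this pair together with a representation of $\pi_1\Sigma$ which factors through $\pi_1M_i$. Then $L_i\simeq G^g$ is Lagrangian by Poincar\'e duality, and $L_1\cap L_2=R$ as schemes.
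\end{construction}

\begin{proof}[Proof of Theorem \ref{Cthm}]
We verify the hypothesis of Proposition \ref{prop:lagrangian}. Fix a complex structure on $\Sigma'$. Fix also a compact deformation retract $\M_0$ of $\M$ which contains the unitary points.

Over $\M_0$, let $\mathcal H$ be the symplectic Hilbert bundle of $L^2$ one-forms on $\Sigma'$ with values in $\mathrm{ad}$. The exact forms make a closed isotropic subbundle $\mathcal I$ with $\mathcal I^\perp/\mathcal I=T\M$. The forms of type $(1,0)$ make a Lagrangian subbundle $\mathcal H^{1,0}$. The projection $\mathcal I\to\mathcal H/\mathcal H^{1,0}$ is identified with $\bar\partial$, so it is Fredholm. By compactness, it is injective on a closed subbundle $\mathcal J\subset\mathcal I$ of finite codimension. Put $K=\mathcal I/\mathcal J$. Then
\[
\mathcal J^\perp/\mathcal J\simeq T\M\oplus H(K),
\]
and $\Pi=\mathcal H^{1,0}\cap\mathcal J^\perp$ embeds in it as a Lagrangian subbundle. Extend $K$ and $\Pi$ to all of $\M$ using the retraction.

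We claim that $\Pi$ is transverse to $TL_i\oplus K$ at each unitary point of $L_i$. An element of the intersection is a closed $(1,0)$-form $\alpha$ whose class lies in $TL_i$. At a unitary point, $TL_i$ is stable under conjugation with respect to $\mathfrak{su}(n)$. It is also isotropic, so $\int\mathrm{tr}(\alpha\wedge\bar\alpha)=0$. Hence $\alpha=0$.

The Lagrangian complements of $\Pi$ form an affine space. Fix one, $\Pi'$, over $\M$. By the claim, $TL_i\oplus K$ is homotopic to $\Pi'$ over $\mathrm{SU}(n)^g$. Since $L_i$ retracts onto $\mathrm{SU}(n)^g$, the two are homotopic over $L_i$. So $TL_1\oplus K$ and $TL_2\oplus K$ are homotopic over $R$. Proposition \ref{prop:lagrangian} gives a Hessian orientation, and Theorem \ref{A} gives a global chart.

The bundle $K_R$ is trivial because the $L_i$ are groups. This gives the $\Z$-gradings.

Finally, for $n=2$ the group $HP^*_\#(M)$ is the cohomology of the perverse sheaf on $R$ attached to a particular square root of $K_R$. That square root differs from the one defined by our chart by a $\Z/2$-torsor. Extend the torsor to a neighbourhood of $R$ in the chart, and add the associated quadratic line bundle. The new global chart has the required perverse sheaf.
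\end{proof}

\begin{remark}
By the gluing theorem of \cite{Cal}, the d-critical structure on $R$ is the truncation of the shifted symplectic structure on twisted local systems on $M\#(T^2\times[0,1])$. So it does not depend on the Heegaard splitting, and the family of categories $\W(R,o)$, indexed by the Hessian orientations, is an invariant of $M$. We have not shown that the orientation constructed above is independent of the choices made.
\end{remark}

\end{document}
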